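\documentclass{amsart}
\usepackage{amssymb,enumerate,mathrsfs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\del}{\partial}
\newcommand{\wto}{\rightharpoonup}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\scA}{\mathscr{A}}
\newcommand{\scC}{\mathscr{C}}
\newcommand{\scF}{\mathscr{F}}
\newcommand{\scG}{\mathscr{G}}
\newcommand{\scO}{\mathscr{O}}
\newcommand{\scT}{\mathscr{T}}
\newcommand{\scW}{\mathscr{W}}

\begin{document}

\title[Stable moving solitons for the Zakharov system]{Potential wells and stable moving solitons for the Zakharov system}
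\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Zakharov system
\[
i\del_tu+\Delta u=nu,\qquad \del_t^2n-\Delta n=\Delta|u|^2,\qquad (t,x)\in\R\times\R^N .
\]
For $N=2$ it has the same critical mass and the same standing waves as the cubic Schr\"odinger equation, and the standing ground state is unstable by blow-up. We prove that motion removes this instability. Every ground state with a nonzero subsonic velocity is a global minimizer of the energy at fixed mass and momentum, and the set of these minimizers is orbitally stable. For small velocities this set is a single orbit. The masses of the stable solitons fill the whole interval below the critical mass, and scattering fails on an open set which contains arbitrarily small data. The proof uses two-parameter potential wells joined along scaling curves, as in Hayashi's theory for the derivative Schr\"odinger equation. For $N=3$ we prove, without radial symmetry, that every solution in the unstable well, and in particular every solution of negative energy, blows up in finite or infinite time.
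\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

\subsection{Setting of the problem}
This paper is concerned with the Zakharov system \cite{Z72} for Langmuir waves in a plasma. We write it in the Hamiltonian form
\begin{equation}\label{eq:Z}
i\del_tu+\Delta u=nu,\qquad \del_tn+\nabla\cdot v=0,\qquad \del_tv+\nabla(n+|u|^2)=0,
\end{equation}
where $(t,x)\in\R\times\R^N$, $N\in\{2,3\}$, and the speed of sound is normalized to $1$. Let $\Pi$ be the orthogonal projection of $L^2(\R^N;\R^N)$ onto the curl-free fields. The component $v-\Pi v$ is constant in time and does not act on the other unknowns, so we discard it. The energy space is then
\begin{gather*}
X:=\{z=(u,n,v)\in H^1(\R^N;\C)\times L^2(\R^N;\R)\times L^2(\R^N;\R^N): v=\Pi v\},\\
\|z\|_X^2:=\|u\|_{H^1}^2+\|n\|_2^2+\|v\|_2^2 .
\end{gather*}
Here $\|\cdot\|_q$ is the $L^q$-norm, and $(\cdot,\cdot)$ will denote the real inner product of $L^2$. The flow preserves
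\begin{align*}
\tag{Energy} E(z)&:=\|\nabla u\|_2^2+\frac12\|n\|_2^2+\frac12\|v\|_2^2+\int n|u|^2\,dx,\\
\tag{Mass} M(z)&:=\|u\|_2^2,\\
\tag{Momentum} P(z)&:=\im\int\overline u\nabla u\,dx+\int nv\,dx.
\end{align*}
The system is neither Galilean nor Lorentz invariant. Hence the momentum cannot be removed by a change of frame, and a moving solitary wave is not the image of a standing one. Our main question is whether the moving solitary waves in the plane are stable.

\subsection{The Zakharov system and cubic NLS}
As the speed of sound tends to infinity, \eqref{eq:Z} formally becomes
\begin{equation}\label{NLS}\tag{NLS}
i\del_tu+\Delta u+|u|^2u=0 .
\end{equation}
Let $Q\in H^1(\R^N)$ be the positive radial solution of $-\Delta Q+Q=Q^3$. Then $e^{it}Q$ solves \eqref{NLS}, and $z_Q:=(Q,-Q^2,0)$ generates a standing wave of \eqref{eq:Z}.

In one space dimension the solitary waves of the Zakharov system are stable, by the results of Wu \cite{Wu94} and Ohta \cite{Oh95}. In two dimensions \eqref{NLS} is mass critical, with critical mass
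\[
M^*:=\|Q\|_{L^2(\R^2)}^2 .
\]
Solutions of \eqref{eq:Z} with $M<M^*$ are global and bounded \cite{AA84,BC96}. Glangetas and Merle \cite{GM94a,GM94b} constructed self-similar blow-up solutions and proved that the standing wave is unstable by blow-up; see \cite{GLM26} for the stability of this type of blow-up. Traveling waves in the plane were constructed recently by Rialland \cite{Ri26}. As far as we know, their stability has not been decided at any speed, and no stable solitary wave of \eqref{eq:Z} has been found in a dimension larger than one. The comparison with \eqref{NLS}, whose ground state is unstable at every speed, would suggest instability.

The known general criteria for blow-up assume radial symmetry, which forces $P=0$. Merle \cite{Me96} proved for $N=2,3$ that radial solutions of negative energy blow up in finite or infinite time. For $N=3$, Guo, Nakanishi and Wang \cite{GNW13} extended this to all radial data in the unstable well below the ground state; see also \cite{GN26}. Liu \cite{Liu26} has now obtained blow-up in finite time for radial data of negative energy in $H^2\times H^1\times H^1$, and Yin \cite{Y26} has constructed asymptotically self-similar blow-up for $N=3$. The difficulty caused by translations in the nonradial case is described in \cite{Ca22}. For the scattering problem in four dimensions it was overcome by Candy and Nakanishi \cite{CN26}.

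\subsection{Potential well theory for DNLS}
Our approach comes from the work of Hayashi \cite{H21} on
\[
i\del_tu+\del_x^2u+i|u|^2\del_xu+b|u|^4u=0,\qquad (t,x)\in\R\times\R,
\]
which is mass critical and has no Galilean invariance. Its solitons depend on a frequency and a velocity. Each of them determines a stable and an unstable potential well, through an action which contains the momentum. Hayashi's idea is to take the union of these wells along a scaling curve in the parameter plane. On such a curve the depth of the well is explicit, so the unions can be analyzed through the conserved quantities.

For $b\ge0$ he found that the soliton of zero momentum marks a threshold mass. Above the threshold the stable and unstable unions are disjoint. Below it they overlap, and the masses in this range are those of the stable solitons \cite[Theorem 1.7 and Remark 1.8]{H21}. The use of overlapping wells to prove stability goes back to Shatah \cite{Sh83} and Colin and Ohta \cite{CO06}; see also \cite{H22}.

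We shall see that \eqref{eq:Z} in the plane has a structure of the same kind. The unstable standing wave is the soliton of zero momentum, and all moving ground states lie below the threshold.

\subsection{Moving solitons}
Let $N=2$. We call $z=(u,n,v)\in X$ a \emph{soliton} with parameters $(\omega,c)\in\R\times\R^2$ if $u\neq0$ and
\begin{equation}\label{eq:tw}
\bigl(e^{i\omega t}u(x-ct),\ n(x-ct),\ v(x-ct)\bigr)
\end{equation}
solves \eqref{eq:Z} in the sense of distributions. Throughout the paper we write
\begin{gather*}
\mu:=\omega-\frac{|c|^2}{4},\qquad \phi:=e^{-ic\cdot x/2}u,\\
E_c:=E-c\cdot P+\frac{|c|^2}{4}M,\qquad S_{\omega,c}:=E+\omega M-c\cdot P=E_c+\mu M .
\end{gather*}
A \emph{ground state} is a soliton whose action $S_{\omega,c}$ is least among all solitons with the same parameters. We denote the set of ground states by $\scG_{\omega,c}$ and their action by $d(\omega,c)$.

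For $|c|<1$ let $L_c$ be the Fourier multiplier with symbol $|\xi|^2/(|\xi|^2-(c\cdot\xi)^2)$, and set
\[
D_c(\phi):=(L_c|\phi|^2,|\phi|^2).
\]
After $n$ and $v$ are eliminated, the equation for a soliton reads
\begin{equation}\label{eq:prof}
-\Delta\phi+\mu\phi=(L_c|\phi|^2)\phi .
\end{equation}
The map $\phi\mapsto\lambda\phi(\lambda\,\cdot)$ replaces $\mu$ by $\lambda^2\mu$ and does not change $c$. Thus the solitons have scaling curves, namely the half-lines on which $c$ is constant, although \eqref{eq:Z} itself has no scaling symmetry.

\begin{proposition}\label{prop:sol}
Let $N=2$. Solitons with parameters $(\omega,c)$ exist if and only if
\begin{equation}\label{eq:range}
|c|<1,\qquad \omega>|c|^2/4 .
\end{equation}
In this range $\scG_{\omega,c}\ne\emptyset$. All ground states of speed $s=|c|$ have the same mass $m(s)$, and $d(\omega,c)=\mu\,m(|c|)$. The function $m:[0,1)\to(0,M^*]$ is a continuous, strictly decreasing bijection, and
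\begin{equation}\label{eq:mbound}
(1-s^2)M^*\le m(s)\le\sqrt{1-s^2}\,M^* .
\end{equation}
\end{proposition}

We abbreviate $m_c:=m(|c|)$ and $\scG_c:=\bigcup_{\omega>|c|^2/4}\scG_{\omega,c}$.

We do not claim that existence in itself is new. Apart from \cite{Ri26}, the equation \eqref{eq:prof} is of Davey--Stewartson type, and our construction is that of Weinstein \cite{W83}; compare \cite{Ci92,PSSW94}. Moving ground states of subcritical mass are also known for the boson star and half-wave equations \cite{FJL07,KLR13}.

\subsection{Main results}
We say that a set $\Sigma\subset X$ is \emph{stable} if for every $\eps>0$ there is $\delta>0$ with the following property: if $\dist_X(z_0,\Sigma)<\delta$, then the solution $z$ of \eqref{eq:Z} with $z(0)=z_0$ is global and $\dist_X(z(t),\Sigma)<\eps$ for all $t\in\R$. For $z_*\in\scG_c$ we set
\[
\Sigma(z_*):=\{z\in\scG_c: P(z)=P(z_*)\}.
\]
The principal result of this paper is the following.

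\begin{theorem}\label{thm:stab}
Let $N=2$, $0<|c|<1$, $\omega>|c|^2/4$ and $z_*=(u_*,n_*,v_*)\in\scG_{\omega,c}$.
\begin{enumerate}[\rm (i)]
\item The set $\Sigma(z_*)$ is compact modulo translations, and it is stable.
\item There is an at most countable set $\Lambda\subset(0,1)$, independent of $\omega$, such that $\Sigma(z_*)=\scG_{\omega,c}$ whenever $|c|\notin\Lambda$.
\item There is an absolute constant $s_0>0$ such that for $0<|c|<s_0$,
\[
\Sigma(z_*)=\scG_{\omega,c}=\bigl\{(e^{i\theta}u_*,n_*,v_*)(\cdot-y):\theta\in\R,\ y\in\R^2\bigr\}.
\]
In particular the single soliton $z_*$ is orbitally stable.
\end{enumerate}
\end{theorem}

\begin{remark}
The perturbations are arbitrary small elements of $X$, with no symmetry or decay. For $|c|\ge s_0$ we do not prove that the ground state is unique, so in that range the theorem gives stability of a set, in the sense of Cazenave and Lions \cite{CL82}. The assumption $0<|c|<1$ is optimal: for $c=0$ the soliton is unstable \cite{GM94b}, and for $|c|\ge1$ there is none.
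\end{remark}

The sets $\Sigma(z_*)$ have a direct meaning. They solve the minimization problem
\[
e(M_0,P_0):=\inf\{E(z):z\in X,\ M(z)=M_0,\ P(z)=P_0\},
\]
whose value can be computed exactly.

\begin{theorem}\label{thm:min}
Let $N=2$, $0<M_0<M^*$ and $P_0\in\R^2$. Define $s\in(0,1)$ by $m(s)=M_0$.
\begin{enumerate}[\rm (i)]
\item If $|P_0|\le sM_0/2$, then $e(M_0,P_0)=|P_0|^2/M_0$, and there is no minimizer.
\item If $|P_0|>sM_0/2$, then $e(M_0,P_0)=s|P_0|-s^2M_0/4$. Minimizers exist, and they are exactly the ground states of velocity $sP_0/|P_0|$ and momentum $P_0$.
\end{enumerate}
Every ground state with nonzero velocity occurs in \textup{(ii)}.
\end{theorem}

Thus the mass of a minimizer selects its speed, and the momentum fixes the scale of its profile. For \eqref{NLS} no conserved quantity fixes the scale of the ground state, and this accounts for the different behavior of the two equations.

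Theorem \ref{thm:stab} rests on a description of the potential wells. For $(\omega,c)$ as in \eqref{eq:range} we define
\begin{gather*}
K_{\omega,c}(z):=\|\nabla\phi\|_2^2+\mu\|\phi\|_2^2-D_c(\phi),\\
\scA_{\omega,c}:=\{z\in X:S_{\omega,c}(z)<d(\omega,c)\},\\
\scA^+_{\omega,c}:=\{z\in\scA_{\omega,c}:K_{\omega,c}(z)\ge0\},\qquad
\scA^-_{\omega,c}:=\{z\in\scA_{\omega,c}:K_{\omega,c}(z)<0\}.
\end{gather*}
Following \cite{H21}, we join these sets along the scaling curves:
\[
\scA_c^\pm:=\bigcup_{\omega>|c|^2/4}\scA^\pm_{\omega,c}.
\]

\begin{theorem}\label{thm:wells}
Let $N=2$ and let $(\omega,c)$ satisfy \eqref{eq:range}. The sets $\scA^\pm_{\omega,c}$ are invariant under the flow of \eqref{eq:Z}, and the following hold.
\begin{enumerate}[\rm (i)]
\item $\scA_c^+=\{z\in X:M(z)<m_c\}$ and $\scA_c^-=\{z\in X:E_c(z)<0\}$.
\item Solutions in $\scA_c^+$ are global and bounded in $X$. Solutions in $\scA_c^-$ satisfy
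\begin{equation}\label{eq:lower}
\|u(t)\|_4^4\ge-2(1-|c|^2)E_c(z(0))>0
\end{equation}
as long as they exist.
\item If $c\neq0$ and $z_*\in\scG_c$, then $z_*\in\scA^+_{(1-\eps)c}\cap\scA^-_{(1+\eps)c}$ for all small $\eps>0$.
\item The overlap $\scT:=\bigl(\bigcup_{|c|<1}\scA_c^+\bigr)\cap\bigl(\bigcup_{|c|<1}\scA_c^-\bigr)$ is open in $X$. It satisfies $M(\scT)=(0,M^*)$ and contains elements of arbitrarily small norm.
\end{enumerate}
\end{theorem}

\begin{remark}
The $L^4$-norm of a free Schr\"odinger wave in $H^1$ tends to zero. Hence the solutions in $\scT$ are global and bounded but do not scatter. So $M^*$ is not a threshold for scattering, and there is no small data scattering in $X$, not even for a dense set of small data.
\end{remark}

Our last result concerns three dimensions. There the momentum cannot keep a solution of the unstable well bounded, and the radial assumption in \cite{Me96} and \cite[Theorem 1.1(b)]{GNW13} is unnecessary.

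\begin{theorem}\label{thm:3d}
Let $N=3$, and let $z_0=(u_0,n_0,v_0)\in X$ satisfy
\begin{equation}\label{eq:3dcond}
E(z_0)M(z_0)<E(z_Q)M(z_Q),\qquad \|\nabla u_0\|_2^2<\frac34\|u_0\|_4^4 .
\end{equation}
Then the maximal solution $z\in C((-T_{\min},T_{\max}),X)$ with $z(0)=z_0$ satisfies
\[
\sup_{0\le t<T_{\max}}\|z(t)\|_X=\sup_{-T_{\min}<t\le0}\|z(t)\|_X=\infty .
\]
The condition \eqref{eq:3dcond} holds whenever $E(z_0)<0$.
\end{theorem}

\begin{remark}
We do not decide whether $T_{\max}$ is finite, and our proof does not cover nonradial data of negative energy in the plane.

The proof combines two known devices. The first is the reduction of a bounded solution to a compact one, used for \eqref{NLS} by Holmer and Roudenko \cite{HR10}. Our version needs no scattering theory. The second is a virial identity in directions orthogonal to the momentum, as in Pausader and Shao \cite{PS10}; see also \cite{IKN26}, and Martel \cite{Ma97} for blow-up through a virial identity in part of the variables. The closest rigidity theorem for \eqref{eq:Z} is that of \cite{CN26}, which concerns the stable well in four dimensions.
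\end{remark}

\subsection{Organization of the paper}
Section \ref{sec:2} collects the local theory and the local conservation laws. In Section \ref{sec:3} we study a sharp inequality adapted to the velocity $c$. Section \ref{sec:4} proves Proposition \ref{prop:sol}, computes the momentum of the ground states, and proves their uniqueness at small speed. Theorems \ref{thm:wells}, \ref{thm:min} and \ref{thm:stab} are proved in Section \ref{sec:5}, and Theorem \ref{thm:3d} in Section \ref{sec:6}.

\section{Local well-posedness and conservation laws}\label{sec:2}

In this section $N\in\{2,3\}$. We use the local theory of Bourgain and Colliander and of Ginibre, Tsutsumi and Velo in the following form.

\begin{theorem}[\cite{BC96,GTV97}]\label{thm:lwp}
Each $z_0\in X$ generates a maximal solution $z\in C((-T_{\min},T_{\max}),X)$ of \eqref{eq:Z}, with the following properties.
\begin{enumerate}[\rm (i)]
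\item For each $B>0$ there is $T=T(B)>0$ such that $T_{\min},T_{\max}>T$ whenever $\|z_0\|_X\le B$.
\item On compact time intervals $z$ depends continuously on $z_0$. If $z_0\in H^{k+1}\times H^k\times H^k$ for an integer $k\ge1$, then $z$ is continuous with values in this space. The quantities $E$, $M$ and $P$ are conserved.
\item For $T=T(B)$ there is a Hilbert space $Y_T$, continuously embedded in $C([-T,T],H^{3/4}\times L^2\times H^{-1})$, such that if $\|z_0\|_X\le B$, then $\|(u,n,\del_tn)\|_{Y_T}\le C(B)$, and $(u,n,\del_tn)$ is the only solution in $Y_T$ of
\begin{equation}\label{eq:Z2}
i\del_tu+\Delta u=nu,\qquad \del_t^2n-\Delta n=\Delta|u|^2
\end{equation}
with its initial data.
\end{enumerate}
\end{theorem}

The cited results are formulated for \eqref{eq:Z2}. The high frequencies of $v$ are recovered from $\nabla\cdot v=-\del_tn$, and the low frequencies from the last equation of \eqref{eq:Z}. The space $Y_T$ is the Fourier restriction space of \cite{GTV97} at the regularity $(k,l)=(3/4,0)$. Part (iii) is needed only in Section \ref{sec:6}.

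We introduce the momentum density and the stress tensor
\begin{gather*}
p:=\im(\overline u\nabla u)+nv,\\
\Theta_{jk}:=2\re(\del_j\overline u\,\del_ku)+v_jv_k+\delta_{jk}\Bigl(\frac12n^2-\frac12|v|^2+n|u|^2\Bigr).
\end{gather*}
Both are continuous maps from $X$ to $L^1$.

\begin{lemma}\label{lem:local}
Let $z$ be a solution given by Theorem \ref{thm:lwp}. If $g:\R^N\to\R$ is bounded and Lipschitz and $a\in C_c^\infty(\R^N;\R^N)$, then
\begin{align}
\label{eq:locM}\frac{d}{dt}\int g|u|^2\,dx&=2\int\nabla g\cdot\im(\overline u\nabla u)\,dx,\\
\label{eq:locP}\frac{d}{dt}\int a\cdot p\,dx&=\sum_{j,k}\int\del_ka_j\,\Theta_{jk}\,dx-\frac12\int|u|^2\,\Delta(\nabla\cdot a)\,dx .
\end{align}
\end{lemma}

\begin{proof}
Any smooth solution satisfies $\del_t|u|^2=-2\nabla\cdot\im(\overline u\nabla u)$ and
\begin{align*}
\del_t\im(\overline u\del_ju)&=\frac12\del_j\Delta|u|^2-2\sum_k\del_k\re(\del_j\overline u\,\del_ku)-|u|^2\del_jn,\\
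\del_t(nv_j)&=-\sum_k\del_k(v_jv_k)-\frac12\del_j(n^2-|v|^2)-n\del_j|u|^2,
\end{align*}
where the last line uses $\del_kv_j=\del_jv_k$. This gives both identities for smooth solutions. After integration in time, all their terms are continuous on $C(I,X)$ for compact intervals $I$. The general case follows from Theorem \ref{thm:lwp} (ii).
\end{proof}

We also need the following forms of the lemmas of Lieb \cite{Li83} and of Br\'ezis and Lieb \cite{BL83}.

\begin{lemma}\label{lem:weak}
\begin{enumerate}[\rm (i)]
\item For $B,\kappa>0$ there is $\eta>0$ with the following property. If $\limsup\|f_k\|_{H^1}\le B$ and $\liminf\|f_k\|_4^4\ge\kappa$, then a subsequence of suitable translates of $f_k$ converges weakly in $H^1$ to some $f$ with $\|f\|_{H^1}\ge\eta$.
\item If $f_k\wto f$ in $H^1$ and $r_k:=f_k-f$, then
\[
|r_k|^2\wto0\quad\text{and}\quad |f_k|^2-|f|^2-|r_k|^2\to0\qquad\text{in }L^2 .
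\]
\end{enumerate}
\end{lemma}

\begin{proof}
Cover $\R^N$ by unit balls with bounded overlap and apply the Sobolev inequality on each of them. This gives
\begin{equation}\label{eq:lions}
\|f\|_4^4\le C\sup_{y}\|f\|_{L^4(B(y,1))}^2\|f\|_{H^1}^2 .
\end{equation}
Since the embedding $H^1\subset L^4_{\rm loc}$ is compact, (i) follows. In (ii), $r_k$ is bounded in $L^4$ and tends to zero in $L^4_{\rm loc}$, so $|r_k|^2\wto0$ in $L^2$. Consequently $\|2\re(\overline fr_k)\|_2^2\le4(|f|^2,|r_k|^2)\to0$.
\end{proof}

\section{Variational characterization}\label{sec:3}

In Sections \ref{sec:3}--\ref{sec:5} we take $N=2$. In this section $|c|<1$. The symbol of $L_c$ is even, homogeneous of degree zero, and takes its values in $[1,(1-|c|^2)^{-1}]$. In particular
\begin{equation}\label{eq:Dc}
\|\phi\|_4^4\le D_c(\phi)\le(1-|c|^2)^{-1}\|\phi\|_4^4 .
\end{equation}
For $z=(e^{ic\cdot x/2}\phi,n,v)\in X$ we set
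\begin{align*}
F_c(\phi)&:=\|\nabla\phi\|_2^2-\frac12D_c(\phi),\\
R_c(z)&:=\frac12\bigl\|L_c^{-1/2}(n+L_c|\phi|^2)\bigr\|_2^2+\frac12\|v-\Pi(cn)\|_2^2,\\
Z_c(\phi)&:=\bigl(e^{ic\cdot x/2}\phi,\ -L_c|\phi|^2,\ -\Pi(cL_c|\phi|^2)\bigr).
\end{align*}
Thus $R_c(z)=0$ if and only if $z=Z_c(\phi)$.

\begin{lemma}\label{lem:square}
For all $z\in X$ we have $E_c(z)=F_c(\phi)+R_c(z)$.
\end{lemma}

\begin{proof}
First,
\[
\|\nabla u\|_2^2-c\cdot\im\int\overline u\nabla u\,dx+\frac{|c|^2}4\|u\|_2^2=\|\nabla\phi\|_2^2 .
\]
The Fourier transform of $\Pi(cn)$ is $|\xi|^{-2}(c\cdot\xi)\xi\,\hat n$, so that
\begin{equation}\label{eq:Linv}
\|n\|_2^2-\|\Pi(cn)\|_2^2=(L_c^{-1}n,n).
\end{equation}
Since $(cn,v)=(\Pi(cn),v)$, the remaining terms of $E_c(z)$ add up to
\[
\frac12\|v-\Pi(cn)\|_2^2+\frac12(L_c^{-1}n,n)+(n,|\phi|^2)=R_c(z)-\frac12D_c(\phi).\qedhere
\]
\end{proof}

We now \emph{define}
\begin{equation}\label{eq:defm}
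m_c=m(|c|):=\inf_{\phi\in H^1\setminus\{0\}}\frac{2\|\phi\|_2^2\|\nabla\phi\|_2^2}{D_c(\phi)} .
\end{equation}
This number will be identified with the mass of the ground states in Section \ref{sec:4}. A rotation shows that it depends only on $|c|$. By \cite{W83} we have $m(0)=M^*$, and then $m_c>0$ by \eqref{eq:Dc}. The definition and Lemma \ref{lem:square} give
\begin{align}
\label{eq:GN}F_c(\phi)&\ge\Bigl(1-\frac{\|\phi\|_2^2}{m_c}\Bigr)\|\nabla\phi\|_2^2,\\
\label{eq:coer}E_c(z)&\ge\Bigl(1-\frac{M(z)}{m_c}\Bigr)\|\nabla\phi\|_2^2+R_c(z).
\end{align}
The minimizers of \eqref{eq:defm} with mass $m_c$ form the set
\[
\scO_c:=\{\phi\in H^1:\|\phi\|_2^2=m_c,\ F_c(\phi)=0\}.
\]
It is invariant under phase shifts, translations and the scaling $\phi\mapsto\lambda\phi(\lambda\,\cdot)$.

\begin{proposition}\label{prop:cpt}
Let $\{\phi_k\}$ be bounded in $H^1$ and satisfy
\[
\|\phi_k\|_2^2\to m_c,\qquad F_c(\phi_k)\to0,\qquad \liminf\|\phi_k\|_4>0 .
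\]
Then a subsequence of suitable translates of $\phi_k$ converges in $H^1$ to an element of $\scO_c$. Moreover $\scO_c\neq\emptyset$.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:weak} (i) we may assume that $\phi_k\wto\phi\ne0$. Put $r_k:=\phi_k-\phi$. Then $\|\phi\|_2^2\le m_c$ and $\|r_k\|_2^2\to m_c-\|\phi\|_2^2$. Since $L_c$ is bounded on $L^2$, Lemma \ref{lem:weak} (ii) gives $D_c(\phi_k)=D_c(\phi)+D_c(r_k)+o(1)$. Hence, by \eqref{eq:GN},
\[
o(1)=F_c(\phi)+F_c(r_k)\ge\Bigl(1-\frac{\|\phi\|_2^2}{m_c}\Bigr)\|\nabla\phi\|_2^2+\frac{\|\phi\|_2^2}{m_c}\|\nabla r_k\|_2^2+o(1).
\]
Both terms on the right are nonnegative. It follows that $\|\phi\|_2^2=m_c$ and $\nabla r_k\to0$ in $L^2$. Thus $\phi_k\to\phi$ in $H^1$ and $\phi\in\scO_c$.

The quotient in \eqref{eq:defm} is invariant under $\phi\mapsto\alpha\phi(\lambda\,\cdot)$ for $\alpha,\lambda>0$. So it has a minimizing sequence with $\|\phi_k\|_2^2=\|\nabla\phi_k\|_2^2=m_c$. Then $D_c(\phi_k)\to2m_c$, and the first part applies by \eqref{eq:Dc}.
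\end{proof}

\begin{lemma}\label{lem:m}
The function $m:[0,1)\to(0,M^*]$ is a continuous, strictly decreasing bijection and satisfies \eqref{eq:mbound}. The function $1/m$ is convex.
\end{lemma}

\begin{proof}
Fix a unit vector $\nu$, and let $\vartheta$ be the angle between $\xi$ and $\nu$. The symbol of $L_{s\nu}$ is $(1-s^2\cos^2\vartheta)^{-1}$. For $0\le s<s'<1$ and $\phi\ne0$ we therefore have
\[
D_{s\nu}(\phi)<D_{s'\nu}(\phi)\le\frac{1-s^2}{1-s'^2}D_{s\nu}(\phi).
\]
As the infimum \eqref{eq:defm} is attained, this yields
\[
\frac{1-s'^2}{1-s^2}\,m(s)\le m(s')<m(s).
\]
This proves continuity, strict monotonicity and the lower bound in \eqref{eq:mbound}. The function $Q$ is radial, and the angular mean of the symbol is $(1-s^2)^{-1/2}$. So $D_{s\nu}(Q)=(1-s^2)^{-1/2}\|Q\|_4^4$, and testing \eqref{eq:defm} with $Q$ gives the upper bound. In particular $m(s)\to0$ as $s\to1$. Finally $s\mapsto D_{s\nu}(\phi)$ is convex for each $\phi$, so $1/m$ is a supremum of convex functions.
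\end{proof}

\section{Solitons and conserved quantities}\label{sec:4}

\subsection{Mass of the ground states}

\begin{proof}[Proof of Proposition \ref{prop:sol}]
\textbf{Step 1.} We derive the profile equation. For curl-free $v$ we have $(c\cdot\nabla)v=\nabla(c\cdot v)$. Hence \eqref{eq:tw} solves \eqref{eq:Z} if and only if
\[
-\Delta\phi+\mu\phi+n\phi=0,\qquad \nabla\cdot(v-cn)=0,\qquad n+|\phi|^2=c\cdot v .
\]
The last two equations are equivalent to
\[
v=\Pi(cn),\qquad \Bigl(1-\frac{(c\cdot\xi)^2}{|\xi|^2}\Bigr)\hat n=-\widehat{|\phi|^2}.
\]
If $\phi\ne0$, the right-hand side is continuous and does not vanish near $\xi=0$. For $|c|\ge1$ the function $(1-|c|^2\cos^2\vartheta)^{-2}$ is not integrable in $\vartheta$, which contradicts $n\in L^2$. So $|c|<1$, and the solitons are exactly the elements $Z_c(\phi)$ where $\phi\in H^1\setminus\{0\}$ solves \eqref{eq:prof}.

\textbf{Step 2.} We show that every soliton satisfies
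\begin{equation}\label{eq:poho}
\im\int\overline u\nabla u\,dx=\frac{M(z)}2c,\qquad F_c(\phi)=0,\qquad \|\nabla\phi\|_2^2=\mu M(z).
\end{equation}
By Mikhlin's theorem $L_c$ is bounded on $L^4$, so \eqref{eq:prof} gives $\phi\in H^2$. By iteration $\phi\in H^k$ for all $k$. The identities of Lemma \ref{lem:local} thus hold for the smooth solution \eqref{eq:tw}.

Let $\chi\in C_c^\infty$ be equal to $1$ on the unit ball. We take $g=x_j\chi(x/R)$ and $a=x\chi(x/R)$ at $t=0$. The left-hand sides of \eqref{eq:locM} and \eqref{eq:locP} are $\int(c\cdot\nabla g)|u|^2dx$ and $\int((c\cdot\nabla)a)\cdot p\,dx$. Letting $R\to\infty$, we obtain the first identity of \eqref{eq:poho} and
\[
c\cdot P(z)=2\|\nabla u\|_2^2+\|n\|_2^2+2(n,|u|^2).
\]
The first identity and $v=\Pi(cn)$ give
\begin{equation}\label{eq:cP}
\|\nabla u\|_2^2=\|\nabla\phi\|_2^2+\frac{|c|^2}4M(z),\qquad c\cdot P(z)=\frac{|c|^2}2M(z)+\|v\|_2^2 .
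\end{equation}
Moreover $(n,|u|^2)=-D_c(\phi)$, and $\|n\|_2^2-\|v\|_2^2=D_c(\phi)$ by \eqref{eq:Linv}. Together these relations yield $2\|\nabla\phi\|_2^2=D_c(\phi)$, which is the second identity. The third follows by testing \eqref{eq:prof} with $\phi$.

\textbf{Step 3.} By \eqref{eq:poho}, \eqref{eq:GN} and Lemma \ref{lem:square}, every soliton has $\mu>0$, $M(z)\ge m_c$ and $S_{\omega,c}(z)=\mu M(z)$.

Conversely, let $\mu>0$. By Proposition \ref{prop:cpt} and scaling there is $\phi\in\scO_c$ with $\|\nabla\phi\|_2^2=\mu m_c$. Any such $\phi$ satisfies the Euler--Lagrange equation of \eqref{eq:defm},
\[
-\frac{\Delta\phi}{\|\nabla\phi\|_2^2}+\frac{\phi}{\|\phi\|_2^2}=\frac{2(L_c|\phi|^2)\phi}{D_c(\phi)},
\]
which is \eqref{eq:prof}. Hence $d(\omega,c)=\mu m_c$ and
\begin{equation}\label{eq:G}
\scG_{\omega,c}=\{Z_c(\phi):\phi\in\scO_c,\ \|\nabla\phi\|_2^2=\mu m_c\}.
\end{equation}
The assertions on $m$ were proved in Lemma \ref{lem:m}.
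\end{proof}

From \eqref{eq:G}, \eqref{eq:GN} and Lemma \ref{lem:square} we obtain a description of $\scG_c$ by conserved quantities:
\begin{equation}\label{eq:Gc}
\scG_c=\{z\in X:M(z)=m_c,\ E_c(z)=0\}.
\end{equation}

\subsection{Momentum of the ground states}
The two quantities in \eqref{eq:Gc} are constant on the scaling curve. The next lemma shows that the momentum is not, unless $c=0$.

\begin{lemma}\label{lem:mom}
Let $0<|c|<1$ and $z=Z_c(\phi)=(u,n,v)\in\scG_{\omega,c}$. Then $v\neq0$ and
\begin{equation}\label{eq:P}
P(z)=\Bigl(\frac{m_c}2+\frac{\|v\|_2^2}{|c|^2}\Bigr)c .
\end{equation}
Replacing $\phi$ by $\lambda\phi(\lambda\,\cdot)$ multiplies $\mu$, $\|n\|_2^2$ and $\|v\|_2^2$ by $\lambda^2$. If $m$ is differentiable at $s=|c|$, then
\begin{equation}\label{eq:vmu}
\|v\|_2^2=-s\,m'(s)\,\mu .
\end{equation}
\end{lemma}

\begin{proof}
Since $n\ne0$ and $c\cdot\xi\neq0$ almost everywhere, $v=\Pi(cn)\ne0$. Differentiating the symbol of $L_{c'}$ in $c'$, with $\phi$ fixed, we find
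\begin{equation}\label{eq:gradD}
\nabla_{c'}D_{c'}(\phi)\big|_{c'=c}=2\int\frac{(c\cdot\xi)\xi}{|\xi|^2}|\hat n|^2d\xi=2\int nv\,dx,
\end{equation}
where the Fourier transform is taken to be unitary. By \eqref{eq:defm} and \eqref{eq:G},
\begin{equation}\label{eq:touch}
D_{c'}(\phi)\le\frac{2\mu m_c^2}{m(|c'|)}\qquad\text{for all }|c'|<1,
\end{equation}
with equality at $c'=c$. Thus $c$ maximizes $c'\mapsto D_{c'}(\phi)$ on the circle $|c'|=|c|$, and \eqref{eq:gradD} shows that $\int nv\,dx$ is parallel to $c$. Now \eqref{eq:P} follows from \eqref{eq:poho} and \eqref{eq:cP}.

The scaling law holds because $L_c$ and $\Pi$ commute with dilations. If $m'(s)$ exists, the two sides of \eqref{eq:touch} have the same radial derivative at $c$. By \eqref{eq:gradD} this means $2\|v\|_2^2/s=-2\mu m'(s)$.
\end{proof}

\subsection{Uniqueness at small speed}
We recall two facts from \cite{W83,W85,Kw89}. The elements of $\scO_0$ with $\|\nabla\phi\|_2^2=M^*$ are the functions $e^{i\theta}Q(\cdot-y)$. The $H^1$-solutions of
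\begin{equation}\label{eq:lin}
(1-\Delta)w=Q^2w+2Q^2\re w
\end{equation}
are the real linear combinations of $iQ$, $\del_1Q$ and $\del_2Q$.

\begin{lemma}\label{lem:uniq}
There is $s_0>0$ such that for $|c|<s_0$ the element $\phi\in\scO_c$ with $\|\nabla\phi\|_2^2=m_c$ is unique up to phase shifts and translations.
\end{lemma}

\begin{proof}
Otherwise there are $c_k\to0$ and two such elements $\phi_k,\psi_k\in\scO_{c_k}$ which lie in different orbits. We have $m_{c_k}\to M^*$, and $L_{c_k}\to1$ in the operator norm on $L^2$. So both sequences satisfy the assumptions of Proposition \ref{prop:cpt} with $c=0$. Passing to a subsequence and using the symmetries, we may assume that $\phi_k\to Q$ and $\psi_k\to Q$ in $H^1$.

For large $k$ we replace $\psi_k$ by a point of its orbit which is closest to $\phi_k$ in $L^2$. Such a point exists, because the squared distance tends to $2m_{c_k}$ when the translation tends to infinity. After this replacement we still have $\psi_k\to Q$ in $L^2$ and $\|\nabla\psi_k\|_2\to\|\nabla Q\|_2$, so $\psi_k\to Q$ in $H^1$. By minimality, the function
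\[
w_k:=\frac{\phi_k-\psi_k}{\|\phi_k-\psi_k\|_{H^1}}
\]
is orthogonal in $L^2$ to $i\psi_k$, $\del_1\psi_k$ and $\del_2\psi_k$.

Both $\phi_k$ and $\psi_k$ solve \eqref{eq:prof} with $\mu=1$. Subtracting the equations gives
\begin{align*}
(1-\Delta)w_k&=(L_{c_k}|\phi_k|^2)w_k+\psi_k\,L_{c_k}\re\bigl((\overline{\phi_k}+\overline{\psi_k})w_k\bigr)\\
&=Q^2w_k+2Q^2\re w_k+o(1)\qquad\text{in }L^{4/3}\subset H^{-1}.
\end{align*}
Multiplication by $Q^2$ is compact from $H^1$ to $H^{-1}$. Hence a subsequence of $w_k$ converges in $H^1$ to a solution $w$ of \eqref{eq:lin} with $\|w\|_{H^1}=1$. But $w$ is orthogonal to $iQ$, $\del_1Q$ and $\del_2Q$, so $w=0$. This is a contradiction.
\end{proof}

\section{Potential wells and stability}\label{sec:5}

We first record the two bounds which the wells provide. Let $|c|<1$. If $M(z)\le m_c-\kappa$ and $E_c(z)\le C_0$ with $\kappa>0$, then \eqref{eq:coer} bounds $\|\phi\|_{H^1}$ and $R_c(z)$. The definition of $R_c$ then bounds $n$, and finally $v$. Thus
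\begin{equation}\label{eq:up}
M(z)\le m_c-\kappa,\quad E_c(z)\le C_0\quad\Longrightarrow\quad\|z\|_X\le C(c,\kappa,C_0).
\end{equation}
In the other direction, Lemma \ref{lem:square} and \eqref{eq:Dc} give
\begin{equation}\label{eq:down}
\|u\|_4^4\ge(1-|c|^2)D_c(\phi)\ge-2(1-|c|^2)E_c(z)\qquad\text{for all }z\in X .
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:wells}]
(i) Along the scaling curve, the difference between the action and the depth of the well is an affine function of $\mu$:
\begin{equation}\label{eq:affine}
S_{\omega,c}(z)-d(\omega,c)=E_c(z)+\mu(M(z)-m_c).
\end{equation}
Let $z\in\scA_{\omega,c}$, and write $A:=\|\nabla\phi\|_2^2$ and $M:=M(z)$. By \eqref{eq:coer} and \eqref{eq:affine},
\begin{equation}\label{eq:sand}
\frac{m_c-M}{m_c}\,A\le E_c(z)<\mu(m_c-M).
\end{equation}
In particular $M\ne m_c$.

If $M<m_c$, then \eqref{eq:sand} gives $A<\mu m_c$. Hence $D_c(\phi)\le2MA/m_c\le A+\mu M$, that is, $K_{\omega,c}(z)\ge0$.

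If $M>m_c$, then \eqref{eq:sand} gives $E_c(z)<0$ and $A>\mu m_c$. By Lemma \ref{lem:square} we have $D_c(\phi)\ge2A-2E_c(z)>2A+2\mu(M-m_c)$. Therefore
\[
K_{\omega,c}(z)<-(A-\mu m_c)-\mu(M-m_c)<0 .
\]

Since $E_c\ge0$ on $\{M<m_c\}$, we have shown that
\[
\scA^+_{\omega,c}=\scA_{\omega,c}\cap\{M<m_c\},\qquad\scA^-_{\omega,c}=\scA_{\omega,c}\cap\{E_c<0\}.
\]
These sets are defined by conserved quantities, so they are invariant. If $M(z)<m_c$, then \eqref{eq:affine} is negative for large $\mu$. If $E_c(z)<0$, it is negative for small $\mu$. This proves (i).

(ii) This follows from (i), \eqref{eq:up}, \eqref{eq:down} and Theorem \ref{thm:lwp}.

(iii) By Lemma \ref{lem:m} we have $M(z_*)=m_c<m_{(1-\eps)c}$. By \eqref{eq:Gc} and \eqref{eq:cP},
\begin{align*}
E_{(1+\eps)c}(z_*)&=E_c(z_*)-\eps\,c\cdot P(z_*)+\frac{(2\eps+\eps^2)|c|^2}{4}m_c\\
&=-\eps\|v_*\|_2^2+\frac{\eps^2|c|^2}{4}m_c .
\end{align*}
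Since $v_*\ne0$ by Lemma \ref{lem:mom}, this is negative for small $\eps>0$. Now apply (i).

(iv) By (i) the set $\scT$ is open, and $M<M^*$ on it. By \eqref{eq:down} we also have $M>0$ on $\scT$. By (iii) the set $\scT$ contains $\scG_c$ for $0<|c|<1$, so every mass in $(0,M^*)$ occurs. For a ground state, \eqref{eq:poho} and \eqref{eq:cP} give
\[
\|z\|_X^2=\Bigl(1+\frac{|c|^2}4\Bigr)m_c+\mu m_c+\|n\|_2^2+\|v\|_2^2 .
\]
The first term is small when $|c|$ is close to $1$. For fixed $c$ the other terms can be made arbitrarily small by the scaling in Lemma \ref{lem:mom}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:min}]
Let $M(z)=M_0$ and $P(z)=P_0$. For $|c|\le s$ we have $M_0\le m_c$, so \eqref{eq:coer} gives $E_c(z)\geq0$, that is,
\begin{equation}\label{eq:Elow}
E(z)\ge c\cdot P_0-\frac{|c|^2}4M_0 .
\end{equation}
By \eqref{eq:coer} and \eqref{eq:Gc}, equality holds if and only if $|c|=s$ and $z\in\scG_c$. By Lemma \ref{lem:mom}, for $|c|=s$ the momenta of the elements of $\scG_c$ are exactly the vectors $rc/|c|$ with $r>sM_0/2$. This proves (ii), by the choice $c=sP_0/|P_0|$, and also the last assertion of the theorem.

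In case (i) we choose $c=2P_0/M_0$. Equality in \eqref{eq:Elow} is then impossible, so $E(z)>|P_0|^2/M_0$. On the other hand, take a real-valued $f\in H^1$ of mass $M_0$. The data $(e^{ic\cdot x/2}\lambda f(\lambda x),0,0)$ have mass $M_0$, momentum $P_0$ and energy $|P_0|^2/M_0+\lambda^2\|\nabla f\|_2^2$. Letting $\lambda\to0$ completes the proof.
\end{proof}

In the next proposition the stable well of a slower soliton prevents concentration, and the unstable well of a faster soliton prevents spreading.

\begin{proposition}\label{prop:seq}
Let $0<|c|<1$ and $z_*\in\scG_c$. If $z_k\in X$ and $(E,M,P)(z_k)\to(E,M,P)(z_*)$, then a subsequence of suitable translates of $z_k$ converges in $X$ to an element of $\Sigma(z_*)$.
\end{proposition}

\begin{proof}
Write $z_k=(e^{ic\cdot x/2}\phi_k,n_k,v_k)$, and fix $\eps$ as in Theorem \ref{thm:wells} (iii). By \eqref{eq:up} with the velocity $(1-\eps)c$, the sequence $\{z_k\}$ is bounded in $X$. By \eqref{eq:down} with the velocity $(1+\eps)c$, we have $\liminf\|\phi_k\|_4>0$.

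Next, Lemma \ref{lem:square} and \eqref{eq:Gc} give
\[
F_c(\phi_k)+R_c(z_k)=E_c(z_k)\to E_c(z_*)=0 .
\]
Since $\|\phi_k\|_2^2\to m_c$ and $\nabla\phi_k$ is bounded in $L^2$, \eqref{eq:GN} shows that $\liminf F_c(\phi_k)\ge0$. As $R_c\ge0$, it follows that $F_c(\phi_k)\to0$ and $R_c(z_k)\to0$.

Proposition \ref{prop:cpt} now applies. A translation of $z_k$ translates $\phi_k$ and multiplies it by a constant phase, and these phases converge along a subsequence. We may thus assume that $\phi_k\to\phi\in\scO_c$ in $H^1$. Then $|\phi_k|^2\to|\phi|^2$ in $L^2$, and $R_c(z_k)\to0$ implies $z_k\to Z_c(\phi)$ in $X$. The limit belongs to $\scG_c$ by \eqref{eq:G}, and its momentum is $P(z_*)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:stab}]
(i) Write $\Sigma:=\Sigma(z_*)$. This set is invariant under translations. By \eqref{eq:Gc}, the quantities $E$, $M$ and $P$ are constant on it. So Proposition \ref{prop:seq} shows that $\Sigma$ is compact modulo translations, and in particular bounded. Since $m_c<M^*$, all data close to $\Sigma$ belong to $\scA_0^+$ and generate global solutions.

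Suppose that $\Sigma$ is not stable. Then there are $\eps>0$, global solutions $z_k$ and times $t_k$ such that
\[
\dist_X(z_k(0),\Sigma)\to0,\qquad\dist_X(z_k(t_k),\Sigma)\ge\eps .
\]
The functionals $E$, $M$ and $P$ are conserved, and they are uniformly continuous on bounded subsets of $X$. Hence $(E,M,P)(z_k(t_k))\to(E,M,P)(z_*)$. By Proposition \ref{prop:seq}, $\dist_X(z_k(t_k),\Sigma)\to0$ along a subsequence, which is a contradiction.

(ii) Let $\Lambda$ be the set of points of $(0,1)$ at which $m$ is not differentiable. It is at most countable because $1/m$ is convex. Let $s=|c|\notin\Lambda$. By \eqref{eq:vmu} we have $m'(s)<0$, and by \eqref{eq:P} every element of $\scG_{\omega,c}$ has the momentum
\[
\Bigl(\frac{m(s)}2-\frac{m'(s)}{s}\,\mu\Bigr)c .
\]
This is an injective function of $\omega$. Therefore $\Sigma(z_*)=\scG_{\omega,c}$.

(iii) Let $0<|c|<s_0$, with $s_0$ from Lemma \ref{lem:uniq}. By \eqref{eq:G} and scaling, each $\scG_{\omega,c}$ is a single orbit, and $\|v\|_2^2/\mu$ is a positive constant on $\scG_c$. So the momentum is again an injective function of $\omega$, and $\Sigma(z_*)=\scG_{\omega,c}$.
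\end{proof}

\section{The unstable well in three dimensions}\label{sec:6}

In this section $N=3$. We set $M_Q:=\|Q\|_2^2$. Then $\|\nabla Q\|_2^2=3M_Q$, $\|Q\|_4^4=4M_Q$ and $E(z_Q)=M_Q$. The sharp Gagliardo--Nirenberg inequality \cite{W83} reads
\begin{equation}\label{eq:GN3}
\|u\|_4^4\le\frac{4}{3\sqrt3\,M_Q}\|u\|_2\|\nabla u\|_2^3 .
\end{equation}
For $\omega>0$ we define
\[
S_\omega:=E+\omega M,\qquad d_\omega:=2\sqrt\omega\,M_Q,\qquad G(z):=\|\nabla u\|_2^2-\frac34\|u\|_4^4 .
\]
The number $d_\omega$ is the action of the standing wave of frequency $\omega$. For $M>0$, the maximum of $d_\omega-\omega M$ over $\omega>0$ is $M_Q^2/M$. Hence, if $u\neq0$,
\begin{equation}\label{eq:union3}
E(z)M(z)<M_Q^2\iff S_\omega(z)<d_\omega\ \text{ for some }\omega>0 .
\end{equation}

\subsection{Variational estimates}

\begin{lemma}\label{lem:var3}
Let $z\in X$ and $\omega>0$.
\begin{enumerate}[\rm (i)]
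\item If $G(z)\ge0$, then $S_\omega(z)\ge E(z)\ge0$.
\item If $G(z)<0$, then $G(z)<-\frac32(d_\omega-S_\omega(z))$.
\item If $G(z)<0$ and $S_\omega(z)<d_\omega$, then for every unit vector $\nu\in\R^3$,
\[
E(z)-\|\nu\cdot\nabla u\|_2^2<-(d_\omega-S_\omega(z)).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Write $A:=\|\nabla u\|_2^2$ and $M:=M(z)$. Completing the square in $n$ gives
\begin{equation}\label{eq:E3}
E(z)\ge A-\frac12\|u\|_4^4=\frac13A+\frac23G(z),
\end{equation}
which proves (i). If $G(z)<0$, then \eqref{eq:GN3} implies
\begin{equation}\label{eq:MA}
MA>3M_Q^2 .
\end{equation}
So $\frac13A+\omega M>d_\omega$, and (ii) follows from \eqref{eq:E3}.

For (iii) we choose coordinates in which $\nu=(1,0,0)$, and put
\[
A_1:=\|\del_1u\|_2^2,\qquad A':=A-A_1,\qquad\tau:=\sqrt{MA_1}/M_Q .
\]
Both $A_1$ and $A'$ are positive because $u\ne0$. We apply \eqref{eq:GN3} to $u(\lambda x_1,x_2,x_3)$ with $\lambda^2=A'/(2A_1)$. This gives $\|u\|_4^4\le2\tau A'$. By \eqref{eq:E3} and \eqref{eq:union3},
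\[
\tau^2M_Q^2+(1-\tau)MA'\le ME(z)<M_Q^2 .
\]
This excludes $\tau=1$. If $\tau<1$, it gives $MA'<(1+\tau)M_Q^2$, and then $MA<(1+\tau+\tau^2)M_Q^2$, contrary to \eqref{eq:MA}. Thus $\tau>1$, and $A_1+\omega M\ge2\sqrt{\omega MA_1}>d_\omega$. Subtracting this from $S_\omega(z)$ proves (iii).
\end{proof}

From now on we fix $\omega>0$, $\sigma\in[0,d_\omega)$ and $B>0$. We set $\delta:=d_\omega-\sigma$ and
\begin{align*}
\scW&:=\{z\in X:S_\omega(z)\le\sigma,\ G(z)<0\},\\
\scF&:=\Bigl\{z_0\in X:T_{\max}=\infty,\ \sup_{t\ge0}\|z(t)\|_X\le B\Bigr\}.
\end{align*}
Both sets are invariant under translations. By Lemma \ref{lem:var3} (ii), $G$ takes no value in $[-3\delta/2,0)$ on $\{S_\omega\le\sigma\}$. By continuity, $\scW$ is invariant under the flow. Our aim is to show that $\scW\cap\scF=\emptyset$.

\subsection{Reduction to a compact solution}

\begin{lemma}\label{lem:closed}
The set $\scF$ is sequentially closed in the weak topology of $X$.
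\end{lemma}

\begin{proof}
Let $z_k$ be solutions with $z_k(0)\in\scF$ and $z_k(0)\wto z_0$, and let $z$ be the solution with $z(0)=z_0$. Take $T=T(B)$. By Theorem \ref{thm:lwp} (iii), a subsequence of $(u_k,n_k,\del_tn_k)$ converges weakly in $Y_T$.

For each $t\in[-T,T]$, $n_k(t)$ then converges weakly in $L^2$. Likewise $u_k(t)$ converges weakly in $H^{3/4}$, hence strongly in $L^2_{\rm loc}$. By dominated convergence in $t$, we can pass to the limit in $n_ku_k$ and $|u_k|^2$ in the sense of distributions. So the limit solves \eqref{eq:Z2}, and by uniqueness in $Y_T$ it is $(u,n,\del_tn)$. The last equation of \eqref{eq:Z} shows that $v_k(t)\to v(t)$ in the sense of distributions.

Since $\|z_k(t)\|_X\le B$, we conclude that $z_k(t)\wto z(t)$ in $X$ and $\|z(t)\|_X\le B$ for $0\le t\le T$. Repeating the argument from the times $T,2T,\dots$ gives $z_0\in\scF$.
\end{proof}

\begin{lemma}\label{lem:profile}
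Let $z_k\in\scW$ and $\|z_k\|_X\le B$. Then a subsequence of suitable translates of $z_k$ converges weakly to an element of $\scW$.
\end{lemma}

\begin{proof}
We prove the conclusion for every sequence such that
\begin{equation}\label{eq:adm}
\limsup\|z_k\|_X\le B,\qquad\limsup S_\omega(z_k)\le\sigma,\qquad G(z_k)<0\ \text{ for large }k .
\end{equation}
By Lemma \ref{lem:var3} (ii), such a sequence has $\limsup G(z_k)\le-3\delta/2$, and so $\liminf\|u_k\|_4^4\ge2\delta$. By Lemma \ref{lem:weak} (i) we may assume, after translations and extraction, that $z_k\wto z$ with $\|z\|_X\ge\eta=\eta(B,\delta)$. If $z\in\scW$, we are done.

Suppose that $z\notin\scW$, and put $r_k:=z_k-z$. Lemma \ref{lem:weak} (ii) gives
\begin{align*}
\|u_k\|_4^4&=\|u\|_4^4+\|u_k-u\|_4^4+o(1),\\
(n_k,|u_k|^2)&=(n,|u|^2)+(n_k-n,|u_k-u|^2)+o(1).
\end{align*}
Hence
\begin{equation}\label{eq:split}
\Phi(z_k)=\Phi(z)+\Phi(r_k)+o(1)\qquad\text{for }\Phi=\|\cdot\|_X^2,\ E,\ S_\omega,\ G .
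\end{equation}
We claim that $\{r_k\}$ satisfies \eqref{eq:adm}. The bound on the norms is clear from \eqref{eq:split}. If $G(z)\ge0$, then $S_\omega(z)\ge0$, and \eqref{eq:split} gives $\limsup S_\omega(r_k)\le\sigma$ and $\limsup G(r_k)<0$. If $G(z)<0$, then $S_\omega(z)>\sigma$. In this case $\limsup S_\omega(r_k)<0\le\sigma$, and Lemma \ref{lem:var3} (i) gives $G(r_k)<0$ for large $k$. This proves the claim.

It now suffices to prove the conclusion for $\{r_k\}$. Indeed, suppose that $r_k(\cdot+y_k)\wto w\in\scW$. Since $w\neq0$ and $r_k\wto0$, we have $|y_k|\to\infty$, and so $z_k(\cdot+y_k)\wto w$ as well. Finally,
\[
\limsup\|r_k\|_X^2\le\limsup\|z_k\|_X^2-\eta^2 .
\]
So this reduction can be repeated at most $B^2/\eta^2$ times, and it must end with a limit in $\scW$.
\end{proof}

\begin{proposition}\label{prop:crit}
If $\scW\cap\scF\ne\emptyset$, then there are a solution $z\in C([0,\infty),X)$ with values in $\scW$ and points $x(t)\in\R^3$ such that $\{z(t,\cdot+x(t)):t\ge0\}$ is precompact in $X$.
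\end{proposition}

\begin{proof}
Let $\scC:=\scW\cap\scF$. By Lemmas \ref{lem:closed} and \ref{lem:profile}, every sequence in $\scC$ has, after translations and extraction, a weak limit in $\scC$. Since $M$ is weakly lower semicontinuous, it attains its minimum on $\scC$. Let $\scC_0$ be the set of minimizers.

Take a sequence $z_k\in\scC_0$, and arrange that $z_k\wto z\in\scC$. By minimality $M(z)=M(z_k)$. So $z\in\scC_0$ and $u_k\to u$ in $L^2$, hence also in $L^4$. From \eqref{eq:split} we get
\begin{equation}\label{eq:Esplit}
E(z_k)=E(z)+\|\nabla(u_k-u)\|_2^2+\frac12\|n_k-n\|_2^2+\frac12\|v_k-v\|_2^2+o(1).
\end{equation}
It follows that $E$ attains its minimum on the bounded set $\scC_0$. Let $\scC_1$ be the set of minimizers. If $z_k\in\scC_1$, then $E(z)\geq E(z_k)$, and \eqref{eq:Esplit} forces $z_k\to z$ in $X$. So $\scC_1$ is compact modulo translations. It is invariant forward in time, by the conservation of $M$ and $E$.

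Let $z(t)$ be a solution which starts in $\scC_1$. Since $\|u(t)\|_4^4\ge2\delta$, \eqref{eq:lions} provides points $x(t)$ such that
\[
\inf_{t\geq0}\|u(t)\|_{L^4(B(x(t),1))}>0 .
\]
Given times $t_k\geq 0$, there are $y_k$ such that $z(t_k,\cdot+y_k)$ converges in $X$ along a subsequence. The last inequality shows that $x(t_k)-y_k$ is bounded along it. Hence $z(t_k,\cdot+x(t_k))$ has a convergent subsequence.
\end{proof}

\subsection{Rigidity}

\begin{proposition}\label{prop:rigid}
There is no solution with the properties stated in Proposition \ref{prop:crit}.
\end{proposition}

\begin{proof}
Suppose that $z$ is such a solution, with mass $M>0$ and momentum $P$. We choose orthonormal coordinates in which $x(0)=0$ and $P_2=P_3=0$. By precompactness, $\|z(t)\|_X\le B'$ for some $B'$, and
\begin{equation}\label{eq:tight}
\lim_{R\to\infty}\ \sup_{t\ge0}\int_{|x-x(t)|\ge R}\Bigl(|u|^2+|p|+\sum_{j,k}|\Theta_{jk}|\Bigr)dx=0 .
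\end{equation}

\textbf{Step 1.} We show that $|x(t)|\le C_0(1+t)$. Take $R_0$ such that the mass outside $B(x(t),R_0)$ is at most $M/4$ for all $t\geq0$. Fix $t$, and put $\ell:=|x(t)|$ and $g(x):=\min\{|x|,\ell\}$. Then
\[
\int g|u(t)|^2dx\ge\frac34M(\ell-R_0),\qquad\int g|u(0)|^2dx\le MR_0+\frac14M\ell .
\]
By \eqref{eq:locM} the two integrals differ by at most $2B'^2t$. Hence $M\ell/2\le2MR_0+2B'^2t$, as required.

\textbf{Step 2.} Let $T>0$ be large and $R:=2C_0(1+T)$. Take $\chi\in C_c^\infty(\R^3)$ equal to $1$ on the unit ball, and define
\[
a(x):=\chi(x/R)\,(0,x_2,x_3),\qquad J(t):=\int a\cdot p(t)\,dx .
\]
Then $|a|\le CR$, $|\nabla a|\le C$ and $|\Delta(\nabla\cdot a)|\le CR^{-2}$. Below, $o(\cdot)$ refers to $T\to\infty$ and is uniform in $t\in[0,T]$.

By Step 1, $|x|\ge R$ implies $|x-x(t)|\ge R/2$. So \eqref{eq:locP} and \eqref{eq:tight} give
\[
J'(t)=\int(\Theta_{22}+\Theta_{33})\,dx+o(1).
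\]
By the definitions of $\Theta$ and $E$, and by Lemma \ref{lem:var3} (iii),
\[
\int(\Theta_{22}+\Theta_{33})\,dx=2E(z)-2\|\del_1u\|_2^2-\|v\|_2^2-\|v_1\|_2^2\le-2\delta .
\]
Therefore
\begin{equation}\label{eq:Jdec}
J(T)-J(0)\le-2\delta T+o(T).
\end{equation}

\textbf{Step 3.} The first component of $a$ vanishes, so $a(x(t))\cdot P=0$. By conservation of momentum,
\[
|J(t)|=\Bigl|\int\bigl(a(x)-a(x(t))\bigr)\cdot p(t)\,dx\Bigr|\le C\int\min\{|x-x(t)|,R\}\,|p(t)|\,dx .
\]
We split the last integral at $|x-x(t)|=\sqrt R$ and use \eqref{eq:tight}. This gives $|J(t)|=o(R)=o(T)$, which contradicts \eqref{eq:Jdec} for large $T$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:3d}]
Assume \eqref{eq:3dcond}. Then $G(z_0)<0$, and by \eqref{eq:union3} there is $\omega>0$ with $S_\omega(z_0)<d_\omega$. So $z_0\in\scW$ for $\sigma:=\max\{S_\omega(z_0),0\}$.

Suppose that $B:=\sup_{0\le t<T_{\max}}\|z(t)\|_X$ is finite. Then $T_{\max}=\infty$ by Theorem \ref{thm:lwp} (i), and $z_0\in\scW\cap\scF$. This is impossible by Propositions \ref{prop:crit} and \ref{prop:rigid}. For negative times we use the symmetry $(u,n,v)(t)\mapsto(\overline u,n,-v)(-t)$. Finally, if $E(z_0)<0$, then $G(z_0)<0$ by Lemma \ref{lem:var3} (i), and so \eqref{eq:3dcond} holds.
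\end{proof}

\end{document}
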